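\documentclass[12pt,reqno]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}

\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Minimum number of colourings.\\ The Birkhoff--Lewis inequality below five}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
In 1946, Birkhoff and Lewis [Chromatic polynomials, Trans. Amer. Math. Soc. 60 (1946), 355--451] conjectured that the chromatic polynomial of a planar graph on $n\ge3$ vertices is at least $x(x-1)(x-2)(x-3)^{n-3}$ for all real $x\ge4$, and they proved this for $x\ge5$. We prove the inequality for all $x\ge5-\eps$, where $\eps>0$ is an absolute constant, and determine when equality holds. In particular, the real chromatic roots of planar graphs are bounded above by a constant smaller than $5$.
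\end{abstract}

\maketitle

\section{Introduction}

For a graph $G$ and a positive integer $x$, let $P_G(x)$ be the number of maps from $V(G)$ to $\{1,\dots,x\}$ that give adjacent vertices different values. This number is a polynomial in $x$, the \emph{chromatic polynomial} of $G$, so it can be evaluated at any real $x$.

Knox and Mohar \cite{KM1} discuss two old conjectures on the extreme values of this polynomial. One, due to Tomescu, is an upper bound for connected graphs of chromatic number $k\ge4$. They proved it for $k=4$ and $k=5$ \cite{KM1,KM2}. Fox, He and Manners \cite{FHM} proved it for $x=k$, and Sun, Wang and Zeng \cite{SWZ} have recently proved it for all integers $x\ge k$.

The other conjecture, which is our subject, is a lower bound for planar graphs. Call a plane triangulation \emph{stacked} if it can be built from a triangle by repeatedly inserting a vertex of degree $3$ into a face. Each insertion multiplies the chromatic polynomial by $x-3$, so a stacked triangulation on $n$ vertices has chromatic polynomial
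$$
  f_n(x)=x(x-1)(x-2)(x-3)^{n-3}.
$$

\begin{conjecture}[Birkhoff and Lewis, 1946]\label{conj:BL}
If $G$ is a planar graph on $n\ge3$ vertices, then $P_G(x)\ge f_n(x)$ for every real $x\ge4$.
\end{conjecture}

The inequality holds for $x\ge5$ by the work of Birkhoff \cite{Bi30} and of Birkhoff and Lewis \cite{BL46}. At $x=4$ it is the Four-Colour Theorem. Between $4$ and $5$ even the positivity of $P_G(x)$ is open, and Dong's survey \cite{Dong} records that it is not known on any interval $(5-\eps,5)$. Real chromatic roots of planar graphs come arbitrarily close to $4$ \cite{Royle}. Their complex chromatic roots are dense in a neighbourhood of $5$ \cite{Sokal}, so no zero-free disc can provide such an interval.

We show that the conjecture holds beyond the threshold of 1946.

\begin{thm}\label{thm:main}
There is an absolute constant $\eps>0$ with the following property. Let $G$ be a planar graph on $n\ge3$ vertices and let $x\ge5-\eps$ be real. Then
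$$
  P_G(x)\ge x(x-1)(x-2)(x-3)^{n-3},
$$
with equality if and only if $G$ is a stacked triangulation. In particular, no planar graph has a chromatic root in $[5-\eps,\infty)$.
\end{thm}

Our $\eps$ is extremely small, and Conjecture~\ref{conj:BL} remains open for $4<x<5-\eps$. The proof uses neither a computer nor the Four-Colour Theorem.

As in \cite[Lemma~2.1]{KM2}, we compare $G$ with $G-v$ and with the graphs obtained by identifying neighbours of $v$. When $v$ has degree $5$ and $x<5$, the comparison contains the negative term $(x-5)P_{G-v}(x)$, and the classical induction breaks down. We absorb this term by finding a set $X\ni v$ of bounded size that can be dismantled completely by further deletions and identifications. The work lies in showing that such a set always exists.

The closest earlier results concern list colouring. Postle \cite{Postle} proved that every planar graph has a subgraph of bounded size to which all $5$-list-colourings of the rest extend. His proof combines separators with a linear isoperimetric inequality of Postle and Thomas \cite{PT}. We follow that plan, and the potential in Lemma~\ref{lem:potential} is modelled on their deficiency. Their theorems do not apply here, since for non-integral $x$ there are no colourings to extend, and every term in our estimates must come from a smaller planar graph. In particular, our reductions cannot begin inside a piece of the triangular lattice, however large, and such pieces need separate treatment.

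\section{Preliminaries}

Our terminology follows \cite{Diestel}. Graphs are simple, and parallel edges created by merging two vertices are replaced by a single edge. Plane graphs are drawn on the sphere, and their minors inherit the drawing. Let $X$ be a set of vertices of a graph $H$. Components of $X$ are those of $H[X]$, but degrees are always taken in $H$. A \emph{leg} of $X$ is an edge with exactly one end in $X$. We write $\ell(X)$ for the number of legs, $\ell_X(v)$ for the number of legs at $v\in X$, and $e(X)$ for the number of edges of $H[X]$. The set of vertices at distance at most $t$ from $X$ is $B_t(X)$. Put
$$
  \kappa(X)=\sum_{v\in X}(6-\deg v),\qquad d(X)=e(X)+\ell(X)-3|X|=\tfrac12\bigl(\ell(X)-\kappa(X)\bigr).
$$
By Euler's formula, $\kappa(V(H))\ge12$ if $H$ is planar with at least three vertices, with equality for triangulations.

\begin{thm}[Lipton and Tarjan \cite{LT}]\label{thm:LT}
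For every $\gamma>0$ there is $C$ such that every planar graph on $s$ vertices has a set of at most $\gamma s$ vertices whose deletion leaves components of order at most $C$.
\end{thm}

The following identity goes back to Oxley \cite{Oxley}, Woodall \cite{Woodall} and Thomassen \cite{Thomassen}.

\begin{lemma}\label{lem:identity}
Let $v$ be a vertex of $H$ with neighbours $v_1,\dots,v_m$, in any order. For non-adjacent $v_i,v_j$ with $i<j$, let $H^{ij}$ be obtained from $H-v$ by joining $v_j$ to $v_{i+1},\dots,v_{j-1}$ and then merging $v_i$ with $v_j$. Each $H^{ij}$ is a minor of $H$, and
$$
  P_H(x)=(x-m)P_{H-v}(x)+\sum P_{H^{ij}}(x).
$$
\end{lemma}

\begin{proof}
To obtain $H^{ij}$, delete the edges $vv_s$ with $s<i$ or $s>j$, and contract $vv_i$ and $vv_j$. For a positive integer $x$, a colouring of $H-v$ extends to $v$ in $x-m+r$ ways, where $r$ counts the indices $j$ for which $v_j$ has the colour of some $v_i$ with $i<j$. Classify these by the largest such $i$.
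\end{proof}

Let $N$ be a large absolute constant, to be chosen in Lemma~\ref{lem:unavoidable}, and let $\eps=50^{-N-1}$. Until the end of the proof of that lemma we fix $x\in[5-\eps,5]$ and $n$, write $P(H)=P_H(x)$, and assume that
\begin{equation}\label{eq:hyp}
  P(H)>0\quad\text{for every planar graph $H$ with fewer than $n$ vertices.}
\end{equation}
All graphs considered are plane and have at most $n$ vertices. By deletion-contraction and \eqref{eq:hyp}, deleting an edge increases $P$. Hence
\begin{equation}\label{eq:crude}
  P(H)\le5^{|X|}P(H-X).
\end{equation}
When a vertex $v$ is understood and $a,b$ are non-adjacent neighbours of $v$, let $H_{ab}$ be obtained from $H-v$ by merging $a$ with $b$. Lemma~\ref{lem:identity} gives $P(H)\ge(x-\deg v)P(H-v)$ and
\begin{equation}\label{eq:two}
  P(H_{ab})\ \le\ P(H)-(x-\deg v)P(H-v)\ \le\ \sum P(H_{a'b'}),
\end{equation}
where the sum is over all non-adjacent pairs of neighbours of $v$.

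A set $X\subseteq V(H)$ is \emph{removable} if it is empty, or if $|X|\le N$, some vertex of $X$ has degree at most $5$, and
$$
  P(H)\ge10^{-|X|}P(H-X).
$$

\begin{lemma}\label{lem:rules}
A set $X\subseteq V(H)$ with $|X|\le N$ is removable in each of the following cases.
\begin{enumerate}[\rm(a)]
\item Some $D\subseteq X$ is removable in $H$, and $X\sm D$ is removable in $H-D$.
\item $X=\{v\}$, and either $\deg v\le4$, or $\deg v=5$ and two neighbours that are not consecutive around $v$ are adjacent.
\item Some $v\in X$ of degree at most $5$ has non-adjacent neighbours $a,b$ such that $H_{ab}$ has a removable set $X'$ with $|X'|<|X|$ and $P(H_{ab}-X')\ge P(H-X)/5$.
\item Some $v\in X$ has degree $5$, the set $W$ of its neighbours outside $X$ has size $3$, and $v$ has a neighbour $a\in X$ with $\ell_X(a)\le2$ such that $X\sm\{v,a\}$ is removable in $H_{bb'}$ for all non-adjacent $b,b'\in W\cup\{a\}$.
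\item $X$ is a union of components of $H$.
\item $X$ is a \emph{diamond}, that is, a set of four vertices of degree $5$ inducing $K_4$ minus an edge.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) and the first case of (b) are immediate. In the second case of (b), $v$ lies on a triangle that splits $H$ into smaller graphs $H_1,H_2$, in which $v$ has degrees $3$ and $4$. Then
$$
  P(H)=\frac{P(H_1)P(H_2)}{x(x-1)(x-2)}\ge\frac{(x-3)(x-4)}{x-2}\cdot\frac{P(H_1-v)P(H_2-v)}{x(x-1)}\ge\frac{P(H-v)}{10}.
$$
In (c), inequalities \eqref{eq:crude} and \eqref{eq:two} give
$$
  P(H)\ge P(H_{ab})-\eps P(H-v)\ge\bigl(2\cdot10^{-|X|}-\eps5^{|X|}\bigr)P(H-X)\ge10^{-|X|}P(H-X).
$$

For (d), let $J=H-(X\sm\{v,a\})$, $K=H-X$ and $j=\ell_X(a)$. If $a$ has two non-adjacent neighbours in $K$, let $\rho$ be the value of $P$ on the graph obtained from $K$ by merging them. Otherwise let $\rho=0$. Lemma~\ref{lem:identity} at $a$ gives $P(J-v)=(x-j)P(K)+\rho$. Applied in $J$, first at $a$ and then at $v$, it gives $P(J)\ge(x-3)\bigl((x-j-1)P(K)+\rho\bigr)$. Since $v$ has degree $4$ in $J$, \eqref{eq:two} yields
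$$
  \sum P(J_{bb'})\ge P(J)-(x-4)P(J-v)\ge(3-j)P(K)+\rho\ge P(K).
$$
There are at most six terms, so some pair has $P(H_{bb'})\ge10^{2-|X|}P(K)/6$. We finish as in (c).

Part (e) follows by induction from (a)--(c), since a planar graph has a vertex of degree at most $5$. For (f), apply (d) with $v$ and $a$ of degrees $2$ and $3$ in $H[X]$. The other two vertices can be deleted in turn by (b).
\end{proof}

To \emph{eliminate} a vertex $v$ of degree at most $5$ is to pass to some $H_{ab}$, or simply to delete $v$ if $\{v\}$ is removable. If $\{v\}$ is not removable, then by (b) any three neighbours of $v$ include a non-adjacent pair. So we can always eliminate $v$ while \emph{sparing}, that is, not merging, any two prescribed neighbours.

Suppose that $|X|\le N$ and that a sequence of eliminations of vertices of $X$ turns $H$ into $H-X$. Here we may merge two vertices of $X$, the result counting as a vertex of $X$. We may also merge a vertex of $X$ that has no legs into a vertex outside $X$. Then $X$ is removable, as we see by applying (a) and (c) from the last step backwards.

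\section{Proof of Theorem \ref{thm:main}}

\subsection*{Fuses}
We first show that a piece of the triangular lattice becomes removable as soon as it loses a leg. Let $\Lambda$ be the ball of radius $3$ in the lattice, labelled as follows.
$$
\setlength{\arraycolsep}{2pt}
\begin{array}{ccccccccccccc}
 & & &1& &2& &3& &4& & & \\
 & &5& &6& &7& &8& &9& & \\
 &10& &11& &12& &13& &14& &15& \\
16& &17& &18& &19& &20& &21& &22\\
 &23& &24& &25& &26& &27& &28& \\
 & &29& &30& &31& &32& &33& & \\
 & & &34& &35& &36& &37& & &
\end{array}
$$
Its \emph{corners}, \emph{side vertices} and \emph{inner vertices} are those of degrees $3$, $4$ and $6$. A \emph{hexagon} of $H$ is a subgraph isomorphic to $\Lambda$ such that
\begin{itemize}
\item vertices at distance two in $\Lambda$ are non-adjacent in $H$, and
\item each of its vertices either has degree at most $5$ in $H$, or has degree $6$ and its neighbours lie on a $6$-cycle.
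\end{itemize}
A \emph{fuse} is the vertex set of a family of hexagons whose intersection graph is connected. It remains a fuse when vertices outside it are deleted or merged with one another. A vertex outside a fuse \emph{grips} it if it is adjacent to a corner and a neighbouring side vertex of one of the hexagons in the family.

Suppose that vertex $6$ of a hexagon has been deleted, and that no other inner vertex has been deleted or merged, except that $7$ may have been merged with non-inner vertices. The \emph{sweep} eliminates $12$, merging $7$ with $19$, and then deletes
$$
  13,\ 11,\ 18,\ 17,\ 24,\ 25,\ 30,\ 31,\ 26,\ 20,\ 14,\ 8
$$
in this order. Each of these has degree at most $4$ when its turn comes. Afterwards all six original neighbours of $19$ have been deleted.

\begin{lemma}\label{lem:fuse}
Let $F$ be a fuse with $|F|\le N$.
\begin{enumerate}[\rm(a)]
\item If some vertex of $F$ has degree at most $5$, then $F$ is removable.
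\item If $|F|<N$ and a vertex $v$ of degree $5$ grips $F$, then one of $\{v\}$, $F$ and $F\cup\{v\}$ is removable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By symmetry, the vertex in question is vertex $1$ or vertex $2$ of a hexagon. In the first case, eliminate $1$, merging $2$ with $5$, delete $6$, and sweep. Then delete the merged vertex $\{7,19\}$, the vertices $3$ and $10$, and finally the merged vertex $\{2,5\}$, which has at most four neighbours left. In the second case, eliminate $2$, merging $7$ into $1$, delete $6$, sweep, and delete $3$ and $5$. This removes the set
$$
  E=\{2,3,5,6,7,8,11,12,13,14,17,18,19,20,24,25,26,30,31\}.
$$

Once two vertices of a triangle of a hexagon are gone, the third has degree at most $4$. So a hexagon that has lost both ends of an edge can be deleted entirely. This disposes of the first hexagon. Now consider a hexagon that meets those already deleted, but has not lost both ends of an edge. Since degrees in $F$ are at most $6$, it has lost only corners, say including $1$. Eliminate $6$, merging $2$ with $5$, and continue with the sweep as in the first case. In this way all of $F$ is removed.

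(b) Let $v$ be adjacent to $1$ and $2$. We may assume that all vertices of $F$ have degree $6$ and that $\{v\}$ is not removable. By Lemma~\ref{lem:rules}(b), each edge at $v$ lies in at most two triangles. The $6$-cycle on the neighbours of $2$ contains the path $1,6,7,3$, so $v$ is adjacent to the sixth neighbour of $2$. Hence $v$ is not adjacent to $3$. Similarly, the $6$-cycle on the neighbours of $1$ contains the path $2,6,5$, so $v$ is not adjacent to $5$.

Apply Lemma~\ref{lem:rules}(d) to $X=E\cup\{1,v\}$ with $a=1$. In each graph $H_{bb'}$ the vertex $2$ has degree at most $5$, and the second sequence above removes $E$. So $X$ is removable, and the rest of $F$ follows as in (a).
\end{proof}

\subsection*{Discharging}
For $Y\subseteq V(H)$, call a face of $H[Y]$ \emph{open} if it contains a leg of $Y$, and \emph{closed} otherwise. Let $k(Y)$ be the number of open faces. A set is \emph{small} if it is a single vertex, or consists of two or three pairwise adjacent vertices of degree $5$.

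Let $Y$ be connected, and let $F\subseteq Y$ be a set of vertices of degree $6$. An \emph{angle} is an occurrence of a vertex on the boundary walk of a face of $H[Y]$. Let $\alpha(v)$ be the number of angles at $v$ in open faces, and let $\alpha(F)=\sum_{v\in F}\alpha(v)$. A vertex of $Y$ is \emph{free} if it has degree $5$ and no neighbour in $F$. A \emph{site} is a free vertex $v$ together with non-adjacent neighbours $a,b\in Y$ such that one of the following holds.
\begin{enumerate}[(S1)]
\item Some common neighbour $u\in Y\sm\{v\}$ of $a$ and $b$ has degree $5$ in $H-v$.
\item The vertex $v$ has a neighbour $y\in Y\sm\{a,b\}$ of degree $5$, and some common neighbour $u\notin\{v,y\}$ of $a$ and $b$ is non-adjacent to $v$ or to $y$.
\item The vertex $v$ lies on an induced path formed by three vertices of degree $5$ in $Y\sm\{a,b\}$.
\end{enumerate}
We use sites through the following property. Let $v\in D\subseteq V(H)\sm\{a,b\}$, and suppose that every vertex of $Y\sm(D\cup\{a,b\})$ has degree at least $5$ in $H_{ab}-(D\sm\{v\})$. Let $t$ be the number of common neighbours of $a$ and $b$ outside $D$. Then
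\begin{equation}\label{eq:gain}
  \text{$D$ is not small,\quad or\quad $|D|\ge2$ and $t\ge1$.}
\end{equation}
Indeed, $D$ contains $u$ in case (S1), $y$ in case (S2), and the whole path in case (S3).

The next lemma is a discharging argument in the style of Wernicke \cite{Wernicke}.

\begin{lemma}\label{lem:discharge}
Let $Y$ and $F$ be as above. Suppose that no non-empty subset of $Y\sm F$ is removable, that each vertex of $Y\sm F$ has at most two legs, and that there is no site. Let $w$ be the number of vertices $v\in Y\sm F$ with $\deg v=5$ or $\alpha(v)>0$. Let $\nu$ be the number of vertices of degree $5$ in $Y$ that are not free. Then
$$
  d(Y)+3k(Y)-6\ \ge\ \alpha(F)+\frac{w}{100}-2\nu.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rules}(b), all degrees in $Y$ are at least $5$, and non-consecutive neighbours of a vertex of degree $5$ in $Y$ are non-adjacent. Give each $v\in Y$ the charge $6-\deg v-\alpha(v)$, and each closed face of length $s$ the charge $3-s$. By Euler's formula, the total charge is $6-3k(Y)-d(Y)$.

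Call a free vertex $v$ \emph{deep} if $\alpha(v)=0$. All its neighbours then lie in $Y$. An angle at a deep vertex $v$ is \emph{wide} if the two neighbours bounding it are non-adjacent. A neighbour $u$ of $v$ is \emph{flanked} if neither of the angles at $v$ next to the edge $vu$ is wide. We move charge as follows.
\begin{itemize}
\item Through each wide angle, a deep vertex sends $0.45$ to a face of length $4$ and $0.55$ to a longer face. It also sends $0.23$ to each flanked neighbour of degree at least $7$.
\item Any other free vertex sends $0.05$ through each of its angles in a closed face of length at least $4$. It also sends $0.01$ to each neighbour $u\in Y$ with $\deg u+\alpha(u)\ge7$.
\end{itemize}

\step{Deep vertices.} Let $v$ be deep, with $q$ wide angles. By (S1), no flanked neighbour has degree $6$. If none has degree $5$, then $v$ sends at least $0.45q+0.23\max\{0,5-2q\}\ge1.13$. Suppose that a flanked neighbour $y$ has degree $5$. By (S2), every other flanked neighbour is consecutive with $y$, so $q\ge1$. Also no wide angle at $v$ lies in a $4$-face, since the vertex opposite $v$ would be non-adjacent to $v$ and (S2) would hold. If $q=1$, then of the three flanked neighbours only the middle one can have degree $5$, and $v$ sends $0.55+0.46$. If $q\ge2$, it sends at least $1.1$. So $v$ ends with charge at most $-0.01$.

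\step{Free vertices with $\alpha=1$.} Such a vertex $v$ starts with charge $0$. Suppose that it sends nothing. Then its neighbours in $Y$ form a path $u_1,\dots,u_j$ with $j\ge3$, consecutive around $v$, and $\deg u_i+\alpha(u_i)\le6$ for all $i$. The ends of the path lie on an open face, so they have degree $5$. The other $u_i$ have degree $5$ by (S1). Thus $\{v,u_1,u_2,u_3\}$ is a diamond, contrary to Lemma~\ref{lem:rules}(f). So $v$ ends with charge at most $-0.01$.

\step{Vertices $u\notin F$ with $\deg u+\alpha(u)\ge7$.} We claim that these also end with charge at most $-0.01$. If $\deg u\le6$, then $u$ receives at most $0.06$. If $\deg u\ge8$, it receives at most $0.23\deg u<\deg u-6.01$. Let $\deg u=7$, and let $A$ be the set of deep vertices of which $u$ is a flanked neighbour. Each vertex of $A$ has exactly two neighbours in common with $u$. These two are non-adjacent, and by (S3) they are not both in $A$. So each component of $A$ has at most two vertices, and is adjacent to two distinct neighbours of $u$ outside $A$. If $|A|\ge5$, then $u$ has only two neighbours outside $A$, and we obtain a $K_{3,3}$ minor. Hence $|A|\le4$, and $u$ receives at most $0.95$.

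\step{Closed faces.} By (S1), a $4$-face has no two opposite wide angles, so it receives at most $1$. By (S3), no face has three consecutive wide angles. So faces of lengths $5$ and $6$ receive at most $1.75$ and $2.3$. A face of length $s\ge7$ receives at most $0.55s\le s-3$. Thus no face ends with positive charge.

\smallskip
All other charges are unchanged. They are $-\alpha(v)$ for $v\in F$, at most $1$ at the remaining vertices of degree $5$, which are not free, and $0$ elsewhere. So the total charge is at most $-\alpha(F)-w/100+2\nu$.
\end{proof}

\subsection*{A potential}
A \emph{patch} in $H$ is a non-empty set $X$ of at most $N$ vertices, together with a family, possibly empty, of disjoint fuses contained in $X$. We write $F$ for their union, and call the vertices of $X\sm F$ \emph{plain}. A subset of $X$ is \emph{admissible} if it is a union of plain vertices and whole fuses. The patch is \emph{stuck} if no non-empty admissible subset is removable. Non-empty admissible subsets of a stuck patch are again stuck patches. In a stuck patch all degrees are at least $5$, all vertices of $F$ have degree $6$, and every component has a leg.

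A vertex of a fuse is \emph{regular} if it has at least four neighbours in that fuse, and each of its other neighbours grips the fuse. Deleting or merging vertices outside the fuse preserves regularity. For a stuck patch $X$, let $\tau(X)$ be the number of fuses plus the number of irregular vertices in them. Let $p(X)$ be the number of vertices of degree $5$ in $X$, and let $h(X)=\sum_C(k(C)-1)$, summed over the components $C$ of $X$. The incidence graph of the components and faces of a plane graph is a tree, so $0\le h(X)\le k(X)-1$. With $\delta=1/400$, put
\begin{align*}
  \Psi(X)&=d(X)-\frac12\sum_{v\in F}\ell_X(v)=\frac12\Bigl(\sum_{v\in X\sm F}\ell_X(v)-\kappa(X)\Bigr),\\
  \Phi(X)&=\Psi(X)+8h(X)+8\tau(X)-\delta p(X).
\end{align*}
Both are additive over components. A stuck patch with one vertex has $\Phi\ge2-\delta$, and any other small stuck patch has $\Phi\ge3-3\delta$.

\begin{lemma}\label{lem:potential}
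Every stuck patch $X$ that is not small satisfies $\Phi(X)\ge7/2$.
\end{lemma}

\begin{proof}
Take a counterexample with $|X|$ minimum, over all graphs $H$. By additivity, $X$ is connected. If $|X|\le4$, then there are no fuses and $\sum_{v\in X}(\deg v-3)-e(X)\le3$. This forces $X$ to be small, a diamond, or a $K_4$ with a vertex of degree $5$. The last two are not stuck. Hence $|X|\ge5$.

\step{Step 1: vertices with many legs.} Suppose that a plain vertex with $j\ge1$ legs is dropped from a patch, while staying in $H$. Then $\Psi$ increases by at most $3-j$, and $k$ does not increase. So after any sequence of such steps, $h$ is at most $k(X)-1=h(X)$.

By minimality, every plain vertex of $X$ with at least three legs therefore has degree $5$ and exactly three legs. Call such vertices \emph{ears}. No two ears are adjacent, for dropping both would leave a stuck patch with at least three vertices and $\Phi<5/2+2\delta$.

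\step{Step 2: splitting a patch.} Let $F\subseteq Z\subseteq X$ with $k(Z)\le k(X)$, and let $v\in Z$ have degree $5$. Take two non-adjacent neighbours of $v$ that are either both plain vertices of $Z$ or both outside $Z$. Eliminate $v$ by merging them. Then delete non-empty removable admissible subsets from what is left of $Z$ for as long as possible. Let $H'$ be the resulting graph and $Y$ the remainder of $Z$. Let $D$ consist of $v$ and the deleted vertices.

Assume that $Y\ne\emptyset$. If the merged pair lies in $Z$, assume also that it survives in $Y$, and that its two members lie in the same component of $H-D$. Then $D$ is a stuck patch in $H$ and $Y$ is a stuck patch in $H'$, both smaller than $X$. Every unmerged vertex of $Y$ that had degree $5$ in $H$ still has degree $5$. Moreover,
\begin{equation}\label{eq:split}
  \tau(D)+\tau(Y)\le\tau(X)\qquad\text{and}\qquad h(D)+h(Y)\le h(X).
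\end{equation}
The first inequality is clear. For the second, let $\phi_1,\dots,\phi_j$ be the faces of $H[D]$ that contain an open face of $H[Z]$, and let $\phi_i$ contain $k_i$ of them. The vertices of a component of $Y$ all lie in one face of $H[D]$. Since the component has a leg, this face is some $\phi_i$. Consequently every leg of $D$ lies in some $\phi_i$, and $k(D)\le j$. Let $Y_i$ be the part of $Y$ in $\phi_i$. Legs of $Y_i$ that shared a face of $H[Z]$ still share a face of $H'[Y_i]$, so $k(Y_i)\le k_i$. Thus $h(D)+h(Y)\le j-1+\sum_i(k_i-1)=k(Z)-1\le h(X)$.

\step{Step 3: a plain vertex $a$ that is not an ear is adjacent to at most $2-\ell_X(a)$ ears.} Suppose otherwise. Drop $2-\ell_X(a)$ of these ears to obtain $X_1$, and let $v$ be another of them. In $X_1$, the vertex $a$ has two legs and $v$ has three. Let $Z=X_1\sm\{a\}$. Then $|Z|\ge3$, since $\deg a\ge5$. Also $k(Z)\le k(X)$, $\Psi(Z)\le\Psi(X)+1$ and $p(Z)\ge p(X)-3$.

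Apply Step 2 to any non-adjacent pair of neighbours of $v$ outside $Z$. If $Y\ne\emptyset$, then $\Psi(D)+\Psi(Y)\le\Psi(Z)$, and so
$$
  \Phi(D)+\Phi(Y)\le\Phi(X)+1+3\delta<9/2+3\delta.
$$
But one of $D$ and $Y$ has at least two vertices, so the left side is at least $5-4\delta$. Hence $Y=\emptyset$ for every pair. By Lemma~\ref{lem:rules}(d), $X_1$ is removable, a contradiction.

\smallskip
Let $X^*$ be obtained from $X$ by dropping all ears. It is non-empty, and by Step 3 its plain vertices have at most two legs. By Step 1, $\Psi(X^*)\le\Psi(X)$ and $h(X^*)\le h(X)$.

\step{Step 4: no component of $X^*$ has a site.} Suppose that $v,a,b$ form a site, and apply Step 2 to them with $Z=X$. The merged vertex $z$ survives, since otherwise Lemma~\ref{lem:rules}(c) would give a removable admissible subset of $X$. If $a$ and $b$ were in different components of $H-D$, then $P(H')=P(H-D)/x$, and $D$ would be removable by the same lemma. So \eqref{eq:split} holds.

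The patch $Y$ is not small. Indeed, if $Y=\{z\}$, then $\deg z\le4$. If $Y$ is a small edge, then its other end has four legs in $X$. If $Y$ is a small triangle, then its other two vertices are adjacent ears. Hence $\Phi(Y)\ge7/2$.

Let $t$ be as in \eqref{eq:gain}. Counting vertices and edges gives
\begin{equation}\label{eq:dsplit}
  d(D)+d(Y)=d(X)+3-t,
\end{equation}
where $d(Y)$ is computed in $H'$. Each vertex of $F$ has at least as many legs in $D$ or $Y$ as it had in $X$, so $\Psi(D)+\Psi(Y)\le\Psi(X)+3-t$. Also $p(D)+p(Y)\ge p(X)-2$. Therefore
$$
  \Phi(X)\ge\Phi(D)+\tfrac12+t-2\delta.
$$
By \eqref{eq:gain} we have $\Phi(D)+t\ge7/2$, so $\Phi(X)>7/2$, a contradiction.

\step{Step 5: counting.} Write $h=h(X)$ and $\tau=\tau(X)$. Sum the inequality of Lemma~\ref{lem:discharge} over the components of $X^*$, and let $w$ and $\nu$ denote the totals. By Lemma~\ref{lem:fuse}(b), no vertex of degree $5$ in $X$ is adjacent to a regular vertex. An irregular vertex has at most three neighbours outside its fuse, so $\nu\le3\tau$. For $v\in F$, the quantity $\ell_{X^*}(v)/2-\alpha(v)$ is at most $0$ if $v$ is regular, and at most $1/2$ otherwise. We obtain
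$$
  \Psi(X^*)\ge3+\frac{w}{100}-3h-7\tau.
$$
Each ear has two neighbours in $X^*$, so by Step 3 there are at most $w+3\tau/2$ ears. Hence $p(X)\le2w+2\tau$, and
$$
  \Phi(X)\ge\Psi(X^*)+8h+8\tau-\frac{w+\tau}{200}.
$$
If $h+\tau\ge1$, the last two inequalities give $\Phi(X)\ge7/2$. Otherwise there are no fuses, so $\Psi(X^*)$ is an integer and $w\ge1$. Then $\Psi(X^*)\ge4$ and $\Phi(X)\ge\Psi(X^*)-\frac12(\Psi(X^*)-3)\ge7/2$. This contradiction completes the proof.
\end{proof}

\subsection*{Finding a removable set}
From now until the end of Lemma~\ref{lem:unavoidable}, let $G$ be a plane triangulation with vertex set $V$, order $n$ and minimum degree $5$. Suppose, for a contradiction, that $G$ has no non-empty removable set. Thus every patch in $G$ is stuck.

Let $U\subsetneq V$ be a smallest set such that $|U|\ge4$, $G-U$ is connected and $d(U)\le3$. Such sets exist, since the complement of a vertex is one. We have $|U|>N$, for otherwise $U$, with no fuses, would contradict Lemma~\ref{lem:potential}. Also
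\begin{equation}\label{eq:outside}
  \kappa(V\sm U)=12-\ell(U)+2d(U)\le18-\ell(U).
\end{equation}

Call a vertex \emph{flat} if it lies in $U$ and has degree $6$, and call a set flat if all its vertices are. If $B_r(y)$ is flat, then unfolding triangles gives a map from the ball of radius $r$ in the triangular lattice onto $B_r(y)$. It extends to the ball of radius $r+1$, and it maps the neighbourhood of each point of the smaller ball bijectively onto the neighbourhood of its image.

\begin{lemma}\label{lem:embed}
If $B_7(y)$ is flat, then the unfolding maps $\Lambda$ onto a hexagon with centre $y$.
\end{lemma}

\begin{proof}
Otherwise two points of $\Lambda$ have the same image, or two points at distance two have adjacent images. In either case the lattice ball of radius $4$ contains a path of length at most $6$ whose two distinct ends have the same image. A shortest such path maps onto a cycle $C$. As $G-U$ is connected, the set $I$ of vertices strictly on one side of $C$ lies in $U$. The graph $G-I$ is connected, and $d(I)\le|C|-3\le3$ by Euler's formula. So $|I|\le3$ by the choice of $U$, and therefore $I$ is flat. A triangulated disc whose interior vertices have degree $6$ unfolds into the lattice, with its boundary becoming a closed walk. This walk turns exactly as our path does, so the path is closed, a contradiction.
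\end{proof}

Let $\emptyset\ne A\subsetneq V$. Each face of $G$ contains zero or two legs of $A$. Joining their midpoints gives disjoint closed curves, which cut the sphere into one region for each component of $A$ or of $V\sm A$. On each side of a curve, the ends of the legs trace a closed walk. The lengths of these two walks add up to the number of legs crossed. If a component $O$ of $V\sm A$ is bounded by $b$ curves, and their walks in $O$ have total length $\lambda$, then Euler's formula gives
\begin{equation}\label{eq:GB}
  \kappa(O)=12-6b+2\lambda-\ell(O).
\end{equation}

\begin{lemma}\label{lem:growth}
Suppose that $A$ has $q\ge1$ components, that $V\sm A$ has $c\ge1$ components, and that $S=B_1(A)\sm A$ is flat. Then $S$ has at most $q+c-1$ components, and
$$
  \ell(B_1(A))\le\ell(A)+2\kappa(V\sm A)+14(q-1)-6c.
$$
\end{lemma}

\begin{proof}
There are $\beta=q+c-1$ curves, and their walks outside $A$ cover $S$. So $S$ has at most $\beta$ components, and $e(S)\ge|S|-\beta$. Let these walks have total length $\lambda$. A walk has length $0$ only if its component is a single vertex, so $|S|\le\lambda+c$. Hence
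$$
  \ell(B_1(A))=6|S|-2e(S)-\ell(A)\le4\lambda+4c+2\beta-\ell(A).
$$
Now substitute $2\lambda=\kappa(V\sm A)-12c+6\beta+\ell(A)$, which follows from \eqref{eq:GB}.
\end{proof}

The next lemma deals with bounded sets that are surrounded by flat vertices.

\begin{lemma}\label{lem:island}
Let $A\subsetneq V$ be connected and contain a vertex of degree other than $6$, and let $\Gamma=B_1(A)\sm A$. Suppose that $|B_2(A)|\le N$, that $B_{50}(\Gamma)$ is flat, and that $\kappa(O)\ge3$ for every component $O$ of $V\sm A$. Then $\kappa(A)<0$.
\end{lemma}

\begin{proof}
Suppose that $\kappa(A)\ge0$. Then $A$ has a vertex of degree $5$. The components $O_1,\dots,O_k$ of $V\sm A$ satisfy $\sum\kappa(O_i)\le12$. So $k\le4$, and the sum over any proper subfamily is at most $9$. Each $O_i$ is bounded by a single curve, so $\Gamma_i=\Gamma\cap O_i$ is connected.

Let $F=A\cap B_{40}(\Gamma)$. We consider graphs $H$ obtained from $G$ by deletions and eliminations in which only vertices of $A\sm F$ are deleted or merged. Let $X$ and $X^+$ be what remains of $A$ and $B_2(A)$ in $H$. A vertex of $G$ is \emph{intact} if it has been neither deleted nor merged.

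\step{Claim 1. If a vertex of $X$ of degree at most $5$ lies in $F$ or has a neighbour in $F$, then $X^+$ is removable in $H$.}

We cut off the sets $O_i$ in rounds, with parameter $j=40,30,20,10$ in turn. Call $O_i$ \emph{live} until $B_1(\Gamma_i)$ has been deleted. Within a round, the \emph{depth} of a vertex is its distance in $G$ from the union of the sets that were live when the round began. At the start of a round, all vertices of depth at most $j$ are intact, and some vertex of depth $j$ has degree at most $5$ or has a neighbour of degree at most $5$. This holds for the first round by hypothesis.

If no vertex of depth $j$ has degree at most $5$, we create one by eliminating such a neighbour and sparing the vertex in question. So we have an intact vertex $u_0$ of depth $j$ and degree at most $5$, and all vertices of smaller depth are intact. Let $u_0,u_1,\dots,u_j$ be a shortest path in $G$ to a live set. By Lemma~\ref{lem:embed}, $u_3$ is the centre of a hexagon of $G$. Its inner vertices are intact, and we label it so that $u_0$ is adjacent to $6$. Eliminate $u_0$, sparing its inner neighbours. Then eliminate $6$, sparing $11$ and $12$, and sweep. At this point all neighbours of $u_3$ in $G$ have been deleted, $u_3$ is the only merged vertex of depth at most $j-3$, and all vertices of depth less than $j-5$ are intact.

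Suppose that $B_1(y)$ is flat, that $y$ and one of its neighbours have been deleted, and that at most one neighbour of $y$ has been merged. Then we can delete all unmerged neighbours of $y$ by going around $y$, since each has lost two neighbours when we reach it. Do this for $y=u_4$, thereby deleting $u_5$. Let $\Omega$ be the component containing $u_5$ of the set of vertices of depth at most $j-5$. The set $\Omega\cap B_1(A)$ is connected in $G$, so we can do the same for each of its vertices in turn. This deletes $B_1(\Gamma_i)$ for every $O_i\subseteq\Omega$, and there is at least one such $O_i$.

If some sets are still live, then all vertices within distance $j-10$ of them are intact. Together with the remainder of $A$, these sets form a union of components of the current graph. Their total $\kappa$ is at most $9$, so the remainder of $A$ has a vertex of degree at most $5$. We eliminate such vertices until the starting condition of the next round holds. When no set is live, the remainder of $A$ is a union of components, and Lemma~\ref{lem:rules}(e) removes it. We have then reached $H-X^+$, which proves the claim.

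\step{Claim 2. If $X$ has a vertex of degree at most $5$, then $X^+$ or a non-empty subset of $X\sm F$ is removable in $H$.}

Take a counterexample with $|X|$ minimum. By Claim 1, all vertices of $F$ have degree $6$, and all vertices of degree $5$ in $X$ are free. Euler's formula gives $\kappa(X)\ge12-\sum\kappa(O_i)\ge0$. The open faces of $X$ are the $k$ faces containing the sets $O_i$, and their boundaries are as in $G$. So \eqref{eq:GB} gives $2\alpha(F)=\ell(X)+6k-\sum\kappa(O_i)$. If no component of $X$ had a site, Lemma~\ref{lem:discharge} would give $d(X)+3k-6>\alpha(F)$. This says that $\kappa(X)<\sum\kappa(O_i)-12\le0$, which is false.

Let $v,a,b$ be a site. In $H_{ab}$, delete non-empty removable subsets of what is left of $X\sm F$ for as long as possible. Let $H'$ be the resulting graph and $Y$ the remainder of $X$, and let $D$ consist of $v$ and the deleted vertices. As in Step 4 of Lemma~\ref{lem:potential}, the merged vertex survives, and $a$ and $b$ lie in the same component of $H-D$. If $Y$ has a vertex of degree at most $5$, then by minimality the remainder of $X^+$ is removable in $H'$, and so $X^+$ is removable in $H$. Hence all degrees in $Y$ are at least $6$.

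By Euler's formula, every component of $H'$ must now contain all the sets $O_i$. So $H'$ is connected, and hence so is $H-D$. Thus $D$, with no fuses, is a stuck patch in $H$ with $h(D)=0$. By \eqref{eq:gain} and Lemma~\ref{lem:potential} we have $d(D)+t\ge4$, so the count \eqref{eq:dsplit} gives $d(Y)<d(X)$. Since $X$ and $Y$ have the same legs, $\kappa(Y)>\kappa(X)\ge0$. So $Y$ has a vertex of degree at most $5$ after all, and the claim follows.

\smallskip
For $H=G$, Claim 2 contradicts our assumption on $G$.
\end{proof}

\begin{lemma}\label{lem:unavoidable}
There is an absolute constant $N$ such that, under assumption \eqref{eq:hyp}, every plane triangulation of order $n$ and minimum degree $5$ has a non-empty removable set.
\end{lemma}

\begin{proof}
Let $L=10^{10}$. Choose integers $0=r_0<r_1<\dots<r_{L^2}$, each sufficiently large in terms of its predecessor, and then choose $N$ sufficiently large. None of the requirements below depends on $x$, $\eps$, $n$ or the graph. Let $G$ be a counterexample, with $U$ as above.

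\step{Step 1: choosing a scale.} Let $Z$ be the set of vertices that are not flat. Give each vertex of $Z\cap U$ its degree as its weight, and give the connected set $V\sm U$ the weight $\ell(U)$. Let $m$ be the total weight. An \emph{$r$-cluster} is a component of $B_r(Z)$, and the \emph{outer} cluster is the one containing $V\sm U$. The number of $r$-clusters is at most $m$ and does not increase with $r$. So for some $r=r_i$ and $R=r_{i+1}$, it drops by at most $m/L^2$ between $r$ and $R$.

Call an $r$-cluster \emph{isolated} if its $R$-cluster contains no other $r$-cluster. At most $2m/L^2$ of the $r$-clusters are not isolated. An \emph{island} is an isolated $r$-cluster of weight at most $L$, other than the outer one. Let $C$ be the union of all $r$-clusters that are not islands.

If $A$ is an island or $A=C$, then $B_R(A)\sm A$ is flat. If $A$ has weight $\omega$, then counting layer by layer gives
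\begin{equation}\label{eq:layers}
  \ell(B_t(A))\le5^{r+t}\omega\quad\text{and}\quad|B_t(A)\cap U|\le5^{r+t}\omega\qquad(0\le t\le R).
\end{equation}
Below, \emph{bounded} means bounded in terms of $r$. We take $R$ and $N$ larger than all such bounds.

\step{Step 2: every island $A$ has $\kappa(A)\le-1$.} Start with $A'=B_{50}(A)$. While some component $O$ of $V\sm A'$ has $\kappa(O)\le2$, add to $A'$ its neighbours in $O$. By Lemma~\ref{lem:growth}, applied to the connected set $V\sm O$, each such step decreases $\ell(A')$. So the process stops after a bounded number of steps, having added only flat vertices. Lemma~\ref{lem:island} then gives $\kappa(A)=\kappa(A')<0$.

\step{Step 3: $C$ has few components.} Let $J$ be the number of islands, so that $\kappa(C)\ge12+J$. Let $p-6$ be the number of vertices of degree $5$ in $C\cap U$. By \eqref{eq:outside},
$$
  J+\ell(U)+\sum_{v\in C\cap U,\ \deg v\ge7}(\deg v-6)\le p.
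$$
Hence $C$ has weight at most $12p$, and $m\le12p+LJ\le2Lp$. So, apart from the outer cluster, $C$ has at most $12p/L+2m/L^2\le16p/L$ components.

Put $A_t=B_t(C)$, and let $c_t$ be the number of components of $V\sm A_t$. For $t\le R$ we have $\kappa(V\sm A_t)\le0$. If $p<L/16$, then $C$ is connected and $\ell(C)$ is bounded. By Lemma~\ref{lem:growth}, $\ell(A_t)$ then decreases strictly until $A_t=V$. So $|U|$ is bounded, contrary to $|U|>N$.

Thus $q=32p/L$ is at least $2$, and $C$ has at most $q$ components. Let $T=8L\cdot5^r$, so that $\ell(C)\le qT$ by \eqref{eq:layers}. For $t<4T$, Lemma~\ref{lem:growth} gives $\ell(A_{t+1})\le\ell(A_t)+14q-6c_t$. It follows that $\ell(A_t)\le57qT$ for $t\le4T$, and that $\sum_{t<4T}c_t\le10qT$. Fix $t\in[T,2T)$ and $t'\in[3T,4T)$ with $c_t,c_{t'}\le10q$.

\step{Step 4: a boundary with few corners.} The layer $S=A_{t+1}\sm A_t$ has at most $57qT$ vertices and at most $11q$ components. Let $M$ be a maximal subset of $S$ whose vertices are at pairwise distance at least $T/4$ in $G[S]$. The balls of radius $T/8-1$ around them in $G[S]$ are disjoint. Each has at least $T/8$ vertices, unless it is the only one in its component. So $|M|\le11q+456q\le500q$.

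Call the sets $B_{T/2}(y)$ with $y\in M$ the \emph{big balls}. They cover $S$ and lie in $A_{t'}$, and all vertices within distance $20$ of them are flat. Delete $A_t$ and the big balls from $G$. Let $X_0$ be the complement of the union of those remaining components that meet $V\sm A_{t'}$. Then $C\subseteq X_0\subseteq A_{t'}$, so $\kappa(X_0)\ge12$. The set $V\sm X_0$ has at most $c_{t'}\le10q$ components, and every leg of $X_0$ starts in a big ball.

By \eqref{eq:layers}, the ratio $|X_0\cap U|/q$ is bounded. Theorem~\ref{thm:LT} therefore gives a set $W\subseteq X_0\cap U$ with $|W|\le q$ such that every component of
$$
  X=(X_0\cap U)\sm W
$$
has at most $N$ vertices.

\step{Step 5: the fuses.} Each big ball is the image of a lattice ball of radius $T/2$. By Lemma~\ref{lem:embed}, the translates of $\Lambda$ inside these lattice balls map onto hexagons. Keep the hexagons that avoid $W$, and group them into fuses by the components of their intersection graph. This makes every component of $X$ a patch.

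Call a vertex of a big ball \emph{exceptional} if it is the image of a corner of one of these lattice balls, or is within distance $6$ of $W$. A flat ball of radius $6$ has at most $127$ vertices, so there are at most $6|M|+127q\le3200q$ exceptional vertices.

Any other vertex $u$ of a big ball is a regular vertex of a fuse. To see this, note that all hexagons through $u$ avoid $W$. If $u$ comes from an interior point of the lattice ball, then it is an inner vertex of one of them. If $u$ comes from a point on a side, then it is a side vertex of one of them. Each of its other two neighbours then forms a triangle with an edge of that side at $u$. That edge joins a corner to a side vertex of a suitable translate of $\Lambda$, so the neighbour lies in the fuse or grips it.

Moreover, every fuse contains an exceptional vertex. Indeed, we can slide one of its hexagons step by step towards a corner of its lattice ball, until it either arrives or becomes adjacent to $W$.

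\step{Step 6: the contradiction.} We sum the terms of $\Phi$ over the components of $X$. By Step 5, the sum of $\tau$ is at most $6400q$. The sum of $h$ is at most the number of components of $V\sm X$, which is at most $10q+q+1\le12q$. A leg at a plain vertex ends in $W$, ends in $V\sm U$, or starts at an exceptional vertex. So the number of such legs is at most $\sum_{v\in W}\deg v+\ell(U)+19200q$. On the other hand, \eqref{eq:outside} gives
$$
  \kappa(X)=\kappa(X_0)-\kappa(W)-\kappa(V\sm U)\ge\sum_{v\in W}\deg v+\ell(U)-6q-6.
$$
So the sum of $\Psi$ is at most $10^4q$. Finally, $X$ has at least $p-6-q$ vertices of degree $5$. The sum of $\Phi$ is therefore at most
$$
  10^4q+8\cdot6412q-\frac{p-6-q}{400}\le62000q-\frac{p}{400}<0.
$$
But every component of $X$ is a stuck patch, and so has $\Phi>0$ by Lemma~\ref{lem:potential}. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
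Let $N$ be as in Lemma~\ref{lem:unavoidable} and $\eps=50^{-N-1}$. Fix $x\ge5-\eps$, and write $P(H)=P_H(x)$ and $f_n=f_n(x)$. We use induction on $n$, so \eqref{eq:hyp} holds. Adding an edge while keeping the graph planar strictly decreases $P$. We may therefore assume that $G$ is a triangulation, and also that $n\ge5$.

If a separating triangle splits $G$ into $G_1$ and $G_2$, then $P(G)=P(G_1)P(G_2)/f_3\ge f_n$. Equality forces $G_1$ and $G_2$ to be stacked. Then $G$ is stacked too, since a stacked triangulation can be built starting from any of its faces.

Suppose now that $G$ has no separating triangle. We show that $P(G)>f_n$. The minimum degree $j$ is $4$ or $5$. Let $v$ be any vertex of degree $j$. Its neighbours induce a cycle, on which no colouring uses a colour three times. Hence
\begin{equation}\label{eq:final}
  P(G)=(x-j)P(G-v)+\sum P(G_{ab}).
\end{equation}
The sum has two terms if $j=4$ and five if $j=5$, and each is at least $f_{n-2}$. Triangulating $G-v$ with $j-3$ edges shows that $P(G-v)\ge f_{n-1}+(j-3)f_{n-2}$. So if $x\ge j$, then for both values of $j$ we obtain $P(G)\ge\bigl((x-3)^2+1\bigr)f_{n-2}>f_n$.

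There remains the case $j=5$ and $x<5$. By Lemma~\ref{lem:unavoidable}, $G$ has a non-empty removable set $X$, and we may choose $v$ in $X$. By \eqref{eq:crude},
$$
  P(G-v)\le5^NP(G-X)\le50^NP(G).
$$
Now \eqref{eq:final} gives $P(G)\ge5f_{n-2}-P(G)/50$. Therefore $P(G)>4f_{n-2}>(x-3)^2f_{n-2}=f_n$.
\end{proof}

\section{Conclusion}

By duality, Theorem~\ref{thm:main} shows that the flow polynomial of every bridgeless planar graph is positive on $[5-\eps,\infty)$. The chromatic polynomial of every graph with no $K_5$ minor is also positive there. By induction and deletion-contraction it suffices to check this for edge-maximal graphs. By Wagner's theorem (see \cite{Diestel}), those with at least four vertices are obtained from plane triangulations and one cubic graph by pasting along edges and triangles. Lemma~\ref{lem:identity} handles the cubic graph, and pasting along cliques preserves positivity.

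The closeness of $x$ to $5$ is needed in Lemma~\ref{lem:rules}(c) and (d), and in the last step of the proof. There we estimate the negative term by \eqref{eq:crude}, which loses a constant factor for each vertex of the removable set. Smaller removable sets would give a larger $\eps$. To approach $x=4$, it seems necessary to compare $P_{G_{ab}}(x)$ with $P_{G-v}(x)$ at a cost that does not grow with the size of the set.

\begin{thebibliography}{99}

\bibitem{Bi30}
G.~D. Birkhoff.
\newblock On the number of ways of colouring a map.
\newblock {\em Proc. Edinburgh Math. Soc. (2)}, 2:83--91, 1930.

\bibitem{BL46}
G.~D. Birkhoff and D.~C. Lewis.
\newblock Chromatic polynomials.
\newblock {\em Trans. Amer. Math. Soc.}, 60:355--451, 1946.

\bibitem{Diestel}
R.~Diestel.
\newblock {\em Graph theory}.
\newblock Springer, fourth edition, 2010.

\bibitem{Dong}
F.~Dong.
\newblock A survey on the study of real zeros of flow polynomials.
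\newblock arXiv:2007.05195.

\bibitem{FHM}
J.~Fox, X.~He, and F.~Manners.
\newblock A proof of Tomescu's graph coloring conjecture.
\newblock {\em J. Combin. Theory Ser. B}, 136:204--221, 2019.

\bibitem{KM1}
F.~Knox and B.~Mohar.
\newblock Maximum number of colourings. I. 4-chromatic graphs.
\newblock arXiv:1708.01781.

\bibitem{KM2}
F.~Knox and B.~Mohar.
\newblock Maximum number of colourings. II. 5-chromatic graphs.
\newblock arXiv:1710.06535; {\em Electron. J. Combin.}, 26(3):P3.40, 2019.

\bibitem{LT}
R.~J. Lipton and R.~E. Tarjan.
\newblock Applications of a planar separator theorem.
\newblock {\em SIAM J. Comput.}, 9:615--627, 1980.

\bibitem{Oxley}
J.~G. Oxley.
\newblock Colouring, packing and the critical problem.
\newblock {\em Quart. J. Math. Oxford Ser. (2)}, 29:11--22, 1978.

\bibitem{Postle}
L.~Postle.
\newblock Linear-time and efficient distributed algorithms for list coloring graphs on surfaces.
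\newblock arXiv:1904.03723.

\bibitem{PT}
L.~Postle and R.~Thomas.
\newblock Five-list-coloring graphs on surfaces II. A linear bound for critical graphs in a disk.
\newblock {\em J. Combin. Theory Ser. B}, 119:42--65, 2016.

\bibitem{Royle}
G.~F. Royle.
\newblock Planar triangulations with real chromatic roots arbitrarily close to 4.
\newblock {\em Ann. Comb.}, 12:195--210, 2008.

\bibitem{Sokal}
A.~D. Sokal.
\newblock Chromatic roots are dense in the whole complex plane.
\newblock {\em Combin. Probab. Comput.}, 13:221--261, 2004.

\bibitem{SWZ}
S.~Sun, Y.~Wang, and J.~Zeng.
\newblock A proof of Tomescu's generalized coloring conjecture.
\newblock arXiv:2612.11866.

\bibitem{Thomassen}
C.~Thomassen.
\newblock The zero-free intervals for chromatic polynomials of graphs.
\newblock {\em Combin. Probab. Comput.}, 6:497--506, 1997.

\bibitem{Wernicke}
P.~Wernicke.
\newblock \"Uber den kartographischen Vierfarbensatz.
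\newblock {\em Math. Ann.}, 58:413--426, 1904.

\bibitem{Woodall}
D.~R. Woodall.
\newblock The largest real zero of the chromatic polynomial.
\newblock {\em Discrete Math.}, 172:141--153, 1997.

\end{thebibliography}

\end{document}
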